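\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{questions}{Questions}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\setlist[enumerate]{label=\textup{(}\roman*\textup{)}}

\title{\textbf{Nearly Best Slices of a Polytope in Every Dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a hyperplane section of nearly maximal volume of a polytope, or of any convex body given by a membership oracle, can be found in randomized polynomial time when the dimension is part of the input. For relative error $\eps$ the running time is $g(\eps)$ times a polynomial of fixed degree, and $g$ cannot be polynomial in $1/\eps$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$. The algorithm also approximates the largest halfspace section through a given point and the smallest section through the centroid. It combines the recently proved Kannan--Lov\'asz--Simonovits conjecture with a new algorithm for tensors of order three. Finally, we prove the three conjectures of Brandenburg, De Loera and Meroni on the hardness of optimal slices, projections and halfspace sections.
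\end{abstract}

\section{Introduction}

Can one find the largest slice of a polytope when the dimension is large? By a \emph{slice} we mean the intersection with an affine hyperplane. We show that the answer is yes up to any fixed relative error, and that the problem becomes NP-hard when the error is inverse quadratic in the dimension.

Brandenburg, De Loera and Meroni \cite{BDM} optimize over slices by visiting the chambers of hyperplane arrangements, which takes polynomial time in fixed dimension. In non-fixed dimension they prove that the volume of the largest slice is $\#$P-hard to compute, and they conjecture the hardness of three further problems. The first of these is raised again in \cite{DLT}.

Exact hardness leaves approximation open, since volumes can be approximated by sampling \cite{DFK}. The obstacle is the nonconvex search over directions. For the diameter and the width of a convex body given by an oracle, even a constant factor is out of reach in randomized polynomial time \cite{BGK}. For halfspace sections, trying random directions can require exponentially many trials \cite{BLO}. For the largest slice, the best guarantee we know of is a constant factor. It comes from cutting orthogonally to the shortest axis of the ellipsoid of inertia \cite{Hen,Fra}.

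\medskip
\noindent\textbf{Our contributions.}
A convex body $K\subset\R^d$ is given by a membership oracle, a ball inside $K$ and a ball containing $K$. For a full-dimensional rational polytope, described by vertices or by facets, these data are available in polynomial time. We write $n$ for the size of the input, including $d$. Our main result is the following approximation scheme.

\begin{theorem}\label{thm:main}
There are a computable function $g$, an absolute constant $C$ and a randomized algorithm with the following property. Given a convex body $K\subset\R^d$, a point $o$ and $0<\eps<1$, it runs in time $g(\eps)\,n^C$ and with probability at least $2/3$ returns
\begin{enumerate}
\item a hyperplane $H$ such that $\vol(K\cap H)$ is at least $1-\eps$ times the maximum over all affine hyperplanes;
\item a halfspace $H^+$ with $o$ on its boundary such that $\vol(K\cap H^+)$ is at least $1-\eps$ times the maximum over all such halfspaces;
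\item the normal of a hyperplane $H$ through the centroid of $K$ such that $\vol(K\cap H)$ is at most $1+\eps$ times the minimum over all such hyperplanes.
\end{enumerate}
\end{theorem}

The degree $C$ does not depend on $\eps$. The function $g$ is enormous, and we do not claim that the algorithm is practical. All three items come from our second contribution, which replaces the exponentially many chambers by a list whose length does not depend on the dimension. For a direction $u$, let $\Phi_u$ be the distribution function of $\ip{x}{u}$ for uniform $x\in K$, normalized to mean $0$ and variance $1$. Up to scaling, its derivative records the volumes of all slices orthogonal to $u$.

\begin{theorem}\label{thm:list}
In randomized time $g(\eps)\,n^C$ one can list at most $g(\eps)$ directions such that, with probability at least $2/3$, every direction $u$ satisfies $\sup|\Phi_u-\Phi_{u'}|\le\eps$ for some $u'$ on the list.
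\end{theorem}

Our third contribution concerns hardness, under polynomial-time Turing reductions. Items (i)--(iii) below are the three conjectures of \cite[Section 4.2]{BDM}. Item (iv) shows that $g$ in Theorem~\ref{thm:main} cannot be polynomial in $1/\eps$ unless $\mathrm{NP}\subseteq\mathrm{BPP}$.

\begin{theorem}\label{thm:hard}
Let $P\subset\R^d$ be a rational polytope, with $d$ part of the input.
\begin{enumerate}
\item For every fixed $i\ge0$ it is NP-hard to find a hyperplane $H$ maximizing the number of $i$-dimensional faces of $P\cap H$, where $P$ is given by its vertices.
\item It is $\#$P-hard to find a hyperplane onto which the orthogonal projection of $P$ has maximal volume, whether $P$ is given by vertices or by facets.
\item It is NP-hard to find a halfspace $H^+$ with the origin on its boundary maximizing $\vol(P\cap H^+)$, where $P$ is given by its facets.
\item It is NP-hard to find a slice whose volume is at least $1-d^{-2}$ times the maximum, even if $P$ is a parallelotope given by its facets.
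\end{enumerate}
\end{theorem}

\begin{table}[ht]
\centering
\def\arraystretch{1.25}
\begin{tabular}{l|c|c}
\textbf{Problem} & \textbf{Exact optimum} & \textbf{Relative error $\eps$}\\\hline
largest slice & NP-hard & $g(\eps)\,n^C$\\
largest central halfspace section & NP-hard & $g(\eps)\,n^C$\\
smallest slice through the centroid & & $g(\eps)\,n^C$\\
slice with most $i$-faces & NP-hard & \\
largest projection & $\#$P-hard &
\end{tabular}
\caption{The results of this paper, all in non-fixed dimension.}
\end{table}

We now describe the earlier work behind the proofs. Most marginals of an isotropic convex body are nearly Gaussian \cite{Kla07}, and for unconditional bodies the exceptions have large coordinates \cite{Kla09}. An optimal slice may be such an exception, so we have to locate the exceptions for an arbitrary body. Our one deep input is the Kannan--Lov\'asz--Simonovits inequality. It is proved in the recent preprint of Bizeul, Klartag and Lehec \cite{BKL}, which builds on work of Song and Zhang, and with an explicit constant in \cite{BK}. We combine it with a covariance formula of Helffer--Sj\"ostrand type \cite{HS} to obtain a tensor that controls all marginals. The links between Poincar\'e inequalities, Stein kernels and normal approximation used there are due to \cite{Cha,CFP}.

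We decompose this tensor greedily, in the spirit of \cite{FK}, and search for its components by random contractions, as in \cite{MSS,SS}. Used alone, a random contraction succeeds with probability $d^{-a}$, where $a$ grows as the signal weakens. The expanding and merging steps of Section~\ref{sec:tensor}, which are new to our knowledge, keep the degree of the running time fixed. The last step uses Maurey's sampling argument \cite{Pis} and a locality argument familiar from algorithms on graphs of bounded degree \cite{See}. On the side of hardness, the largest projection was known to be NP-hard \cite{BG}, and Lemma~\ref{lem:cover} adapts a reduction from \cite{HSV}.

\medskip
\noindent\textbf{Overview:}
Section~\ref{sec:marg} attaches a tensor to a convex body, and Section~\ref{sec:tensor} contains the tensor algorithm. Section~\ref{sec:list} proves Theorem~\ref{thm:list} in a stronger form. Theorems~\ref{thm:main} and~\ref{thm:hard} are proved in Sections~\ref{sec:approx} and~\ref{sec:hard}.

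Throughout, $c$ and $C$ are positive absolute constants. A quantity is \emph{bounded} if it is at most a computable function of the accuracy parameter. An algorithm is \emph{efficient} if its running time is a bounded multiple of a fixed power of the input size. We write $\|\cdot\|_F$ for the Frobenius norm and $P_E$ for the orthogonal projection onto $E$. We describe algorithms in real arithmetic; the estimates tolerate rounding to polynomially many bits. The failure probability of each random step is made negligible by repetition.

\section{Slices and Marginals}\label{sec:marg}

In this section we give two criteria. One says when two directions have nearly the same marginal, and the other says when two marginals are nearly independent.

\subsection{Log-concave measures}

A probability measure has \emph{Poincar\'e constant} $\kappa$ if $\Var F\le\kappa\,\E|\nabla F|^2$ for all locally Lipschitz $F$.

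\begin{theorem}[{\cite[Theorem 1.1]{BKL}}]\label{thm:kls}
A log-concave probability measure with covariance matrix $\Sigma$ has Poincar\'e constant at most $C\|\Sigma\|$, in every dimension.
\end{theorem}

We also use two older facts. A probability density that is a log-concave function times $e^{-|x|^2/2s}$ has Poincar\'e constant $s$ \cite{BL}. Log-concave densities given by oracles can be sampled and put in nearly isotropic position in randomized polynomial time \cite{LV}.

Fix an accuracy parameter $0<s<c$. We efficiently compute a positive definite matrix $W$ and a point $z_0$ such that the uniform random vector $X$ in $W(K-z_0)$ satisfies
\[
|\E X|\le s,\qquad \|\Cov X-I\|\le s .
\]
Then $|X|\le Cd$. For a unit vector $\theta$ let $f_\theta$ and $F_\theta$ be the density and the distribution function of $\ip X\theta$. The hyperplane $H(\theta,t)=\{x:\ip{W(x-z_0)}\theta=t\}$ satisfies
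\begin{equation}\label{eq:vol}
\vol(K\cap H(\theta,t))=\vol(K)\,|W\theta|\,f_\theta(t).
\end{equation}

\begin{lemma}\label{lem:1d}
We have $f_\theta\le C$. On $[-c,c]$ the function $f_\theta$ is $C$-Lipschitz and at least $c$. For $0<h<c$ put
\[
m_\theta(t)=\tfrac1h\min\{F_\theta(t)-F_\theta(t-h),\ F_\theta(t+h)-F_\theta(t)\}.
\]
Then $m_\theta\le f_\theta$ and $\max_{t\in h\mathbb Z}m_\theta(t)\ge(1-Ch)\max f_\theta$.
\end{lemma}

\begin{proof}
The upper and lower bounds on $f_\theta$ are standard for log-concave densities \cite[Section 5]{LV}. The Lipschitz bound on a smaller interval follows since $\log f_\theta$ is concave. Unimodality gives $m_\theta\le f_\theta$. One of the points $\pm c$ is at distance at least $c$ from a mode $t_0$. By concavity of $\log f_\theta$, we get $f_\theta\ge(1-Ch)f_\theta(t_0)$ on an interval of length $3h$ with endpoint $t_0$.
\end{proof}

Let $Y=X+\sqrt s\,Z$, where $Z$ is an independent standard Gaussian vector. For $x,x'\in\R^d$ put
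\[
\varphi_x(\omega)=\E e^{i\omega\ip Yx},\qquad
\dist(x,x')=\sup_{\omega\in\R}\frac{|\varphi_x(\omega)-\varphi_{x'}(\omega)|}{1+\omega^2}.
\]
Clearly $\dist(x,x')\le|x-x'|$. For unit vectors we have
\begin{equation}\label{eq:esseen}
\sup|F_\theta-F_{\theta'}|\le C\alpha^{1/3},\qquad\text{where }\alpha=\dist(\theta,\theta')+s.
\end{equation}
Indeed, the characteristic functions of $\ip X\theta$ and $\ip X{\theta'}$ differ by at most $\min\{\alpha(1+\omega^2),C|\omega|\}$. Now apply Esseen's smoothing inequality \cite[XVI.3]{Fel} with cutoff $\alpha^{-1/3}$.

\subsection{A covariance formula}

The vector $Y$ has a smooth log-concave density $e^{-U}$. By Theorem~\ref{thm:kls} it has an absolute Poincar\'e constant $\kappa\ge1$.

\begin{lemma}\label{lem:hess}
We have $0\preceq\nabla^2U\preceq I/s$ and $\|\nabla^2U(y)-\nabla^2U(y')\|_F\le2s^{-3/2}|y-y'|$.
\end{lemma}

\begin{proof}
Let $\mu_y$ be the law of $X$ given $Y=y$. Its density is proportional to $e^{-|x-y|^2/2s}$ on $W(K-z_0)$, so it has Poincar\'e constant $s$. Let $\bar x$ and $\Sigma_y\preceq sI$ be its mean and covariance. Differentiation gives
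\begin{equation}\label{eq:derU}
\nabla U(y)=(y-\bar x)/s,\qquad \nabla^2U(y)=I/s-\Sigma_y/s^2 .
\end{equation}
Since $U$ is convex, the first claim follows. Let $A$ be symmetric with $\|A\|_F=1$, and put $q(x)=\ip{A(x-\bar x)}{x-\bar x}$. Then $\Var_{\mu_y}q\le4s\tr(A\Sigma_yA)\le4s^2$. The derivative of $\tr(A\Sigma_y)$ along a unit vector $e$ is $s^{-1}\Cov_{\mu_y}(q,\ip xe)$, which is at most $2\sqrt s$ in absolute value.
\end{proof}

Consider the stationary diffusion $\mathrm dY_r=-\nabla U(Y_r)\dd r+\sqrt2\dd\mathcal B_r$, where $\mathcal B$ is a Brownian motion. The derivative $J_r=\partial Y_r/\partial Y_0$ solves $\dot J_r=-\nabla^2U(Y_r)J_r$ with $J_0=I$. Convexity of $U$ gives $\|J_r\|\le1$. For smooth Lipschitz functions $F,G$, real or complex, and every $t>0$,
\begin{equation}\label{eq:cov}
\Big|\Cov(F(Y),G(Y))-\int_0^t\E\ip{\nabla F(Y_r)}{J_r\nabla G(Y_0)}\dd r\Big|\le\kappa e^{-t/\kappa}\sup|\nabla F|\,\sup|\nabla G| .
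\end{equation}
Here $\Cov$ and $\ip\cdot\cdot$ are extended bilinearly. To see this, put $F_r(y)=\E[F(Y_r)\mid Y_0=y]$. Then $\frac{\mathrm d}{\mathrm dr}\E F_rG=-\E\ip{\nabla F_r}{\nabla G}$ and $\nabla F_r(y)=\E[J_r^{\top}\nabla F(Y_r)\mid Y_0=y]$. So the left side equals $|\Cov(F_t,G)|$. The Poincar\'e inequality gives $\Var F_t\le e^{-2t/\kappa}\Var F$, and \eqref{eq:cov} follows.

Fix a bounded $t_0\ge1$ with $\kappa e^{-t_0/\kappa}\le s$, and define
\[
\tau(y)=\int_0^{t_0}\E[J_r\mid Y_0=y]\dd r,\qquad N(b)=\max_{|a|\le1}\big(\Var\ip b{\tau(Y)a}\big)^{1/2}.
\]
Let $\mathcal C$ be the covariance matrix of $\tau(Y)$, viewed as a random vector in $\R^{d^2}$. The trilinear form
\[
T_X(a,b,z)=\ip{\mathcal C^{1/2}(b\otimes a)}z,\qquad a,b\in\R^d,\ z\in\R^{d^2},
\]
satisfies $N(b)=\max_{|a|,|z|\le1}T_X(a,b,z)$. Its three flattenings have norms independent of $d$.

\begin{lemma}\label{lem:flat}
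Put $\Lambda=\sqrt\kappa\,t_0^2s^{-3/2}$. Fixing any one argument of $T_X$ to be a unit vector leaves a matrix of Frobenius norm at most $\Lambda$.
\end{lemma}

\begin{proof}
We have $\|T_X(a,\cdot,\cdot)\|_F^2\le\E|\tau(Y)a|^2\le t_0^2|a|^2$, and likewise for $b$. For the third argument, run the diffusion from $y$ and from $y'$ with the same Brownian motion. The two paths stay within distance $|y-y'|$, and the propagators of the equation for $J$ are contractions. Duhamel's formula and Lemma~\ref{lem:hess} give $\|J_r-J_r'\|_F\le2rs^{-3/2}|y-y'|$. Hence $\tau$ is $t_0^2s^{-3/2}$-Lipschitz in the Frobenius norm, and the Poincar\'e inequality for $Y$ gives $\|\mathcal C\|\le\Lambda^2$.
\end{proof}

\subsection{Comparing and separating directions}

\begin{lemma}\label{lem:compare}
All unit vectors $\theta,\theta'$ satisfy $\dist(\theta,\theta')\le N(\theta-\theta')+Cs$.
\end{lemma}

\begin{proof}
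Put $a=(\theta+\theta')/2$, $b=(\theta-\theta')/2$ and $x_r=a+rb$ for $|r|\le1$. Since $a\perp b$, we have $|x_r|\le1$ and $\ip b{x_r}=r|b|^2$. The function $\psi(r)=e^{(r^2-1)\omega^2|b|^2/2}\varphi_{x_r}(\omega)$ satisfies $\psi(1)=\varphi_\theta(\omega)$ and $\psi(-1)=\varphi_{\theta'}(\omega)$. With $G(y)=e^{i\omega\ip y{x_r}}$,
\[
|\psi'(r)|\le\big|\,r\omega^2|b|^2\,\E G(Y)+i\omega\,\E[\ip YbG(Y)]\,\big|.
\]
Apply \eqref{eq:cov} with $t=t_0$ and $F=\ip\cdot b$, first to $G$ and then to $\ip\cdot{x_r}$. This gives
\[
\E[\ip YbG(Y)]=i\omega\,\E[\ip b{\tau(Y)x_r}G(Y)]+O(s+s|\omega|),\qquad \E\ip b{\tau(Y)x_r}=r|b|^2+O(s).
\]
Therefore $|\psi'(r)|\le\omega^2N(b)+Cs(1+\omega^2)$. Integrate over $[-1,1]$.
\end{proof}

For $t>0$ put $\iota_t(y,z)=\big(t\int_0^t\E\ip y{J_rz}^2\dd r\big)^{1/2}$. This is a seminorm in each argument. Applying \eqref{eq:cov} to $e^{i\omega\ip\cdot y}$ and $e^{i\omega\ip\cdot z}$ gives the criterion for independence:
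\begin{equation}\label{eq:indep}
|\varphi_{y+z}(\omega)-\varphi_y(\omega)\varphi_z(\omega)|\le\omega^2\big(\iota_t(y,z)+\kappa e^{-t/\kappa}|y||z|\big).
\end{equation}

\begin{lemma}\label{lem:compute}
The tensor $T_X$, and $\iota_t(y,z)$ for bounded $t$ and $|y|,|z|\le1$, can be estimated efficiently to any prescribed inverse polynomial accuracy.
\end{lemma}

\begin{proof}
By \eqref{eq:derU}, sampling from $\mu_y$ yields $\nabla U(y)$ and $\nabla^2U(y)$ to inverse polynomial accuracy whenever $|y|$ is at most polynomial. Both maps have bounded Lipschitz constants. By Gronwall's inequality, the Euler scheme for $(Y_r,J_r)$ on a bounded time interval, with a small enough inverse polynomial step, has any prescribed inverse polynomial error in mean square. Its iterates have at most polynomial size with high probability. Since $\|J_r\|\le1$, averages over polynomially many runs estimate $\iota_t$, $\tau(y)$ and $\mathcal C$. Finally, $\|\mathcal C^{1/2}-\widehat{\mathcal C}^{1/2}\|\le\|\mathcal C-\widehat{\mathcal C}\|^{1/2}$ for positive semidefinite matrices.
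\end{proof}

\begin{example}\label{ex:cube}
For the isotropic cube, $J_r$ and $\tau(Y)$ are diagonal with independent, identically distributed entries, so $N$ is a multiple of the maximum norm. Lemma~\ref{lem:compare} then says that a marginal is nearly determined by the large coordinates of its direction. Also $\iota_t(y,z)=0$ when $y$ and $z$ have disjoint supports. Our next task is to compute a substitute for these coordinates for a general body.\hfill$\diamond$
\end{example}

\section{Tensors with bounded flattenings}\label{sec:tensor}

Let $T$ be a symmetric trilinear form on $\R^D$. Define the symmetric matrix $\Gamma(T)$ by $\ip{\Gamma(T)x}x=\|T(x,\cdot,\cdot)\|_F^2$, so that $\tr\Gamma(T)=\|T\|_F^2$. Put $\|T\|=\max_{|x|=1}T(x,x,x)$. By Banach's theorem \cite{Ban}, $\|T\|$ is also the maximum of $|T(x,y,z)|$ over unit vectors. Clearly $\|T\|^2\le\|\Gamma(T)\|$. For a subspace $E$ put $T|_E(x,y,z)=T(P_Ex,P_Ey,P_Ez)$. The goal of this section is the following.

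\begin{theorem}\label{thm:tensor}
Let $\Gamma(T)\preceq I$ and $0<\eta<1$. An efficient randomized algorithm computes vectors $v_j$ with $\sum_jv_jv_j^\top\preceq I$ such that, with high probability,
\[
|T(x,y,z)|\le\eta+g(\eta)\max_j|\ip{v_j}x|\qquad\text{for all unit vectors }x,y,z.
\]
\end{theorem}

\subsection{Deflation}

For $0<\rho<1$, call a subspace $H$ \emph{$\rho$-dense} for a symmetric form $R$ if $\|R|_H\|_F^2>3\rho\dim H$.

\begin{lemma}\label{lem:defl}
There is an operation, called deflation, which takes $R$ and a $\rho$-dense subspace $H$, finds a subspace $E$ with $1\le\dim E\le\dim H$, and replaces $R$ by $R-R|_E$. It has the following properties. Suppose that $\Gamma(T)\preceq I$ and that $R$ arises from $T$ by deflations with subspaces $E_1,\dots,E_m$. Then each deflation takes time polynomial in $D/\rho$, and
\[
m\le D/\rho,\qquad\Gamma(R)\preceq2I,\qquad\sum_jP_{E_j}\preceq\frac2\rho I,\qquad|(T-R)(x,y,z)|\le\frac3\rho\max_j|P_{E_j}x|
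\]
for all unit vectors $x,y,z$.
\end{lemma}

\begin{proof}
Deflation does not increase the Frobenius norm, so $\|R\|_F^2\le D$ throughout. Starting from $E=H$, we run a local search on $\|R|_E\|_F^2-3\rho\dim E$, which is positive at the start. Write $P=P_E$, and define the symmetric matrix $G$ by $\ip{Gx}x=\|R(x,P\,\cdot,P\,\cdot)\|_F^2$. Put $\xi=\rho/D$. There are two moves.

If a unit vector $e\in E$ has $\ip{Ge}e<\rho$, replace $E$ by $E\cap e^\perp$. This lowers $\|R|_E\|_F^2$ by at most $3\ip{Ge}e$, so the objective increases. If unit vectors $e\in E$ and $e'\perp E$ have $\ip{Ge}{e'}>\xi$, rotate $e$ towards $e'$. Along the rotation the objective has initial derivative $6\ip{Ge}{e'}$ and second derivative $O(D)$, so we gain at least $c\xi^2/D$.

The search stops after polynomially many moves, and $E\ne0$ since the objective stays positive. At the end $PGP\succeq\rho P$ and $\|(I-P)GP\|\le\xi$. Expanding the square gives
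\[
\Gamma(R-R|_E)=\Gamma(R)-PGP-(I-P)GP-PG(I-P)\preceq\Gamma(R)-\rho P+\xi I .
\]
The two mixed terms have trace zero, so the trace drops by at least $\rho$. Thus $m\le D/\rho$. Summing the inequalities gives $\Gamma(R)+\rho\sum_jP_{E_j}\preceq(1+m\xi)I\preceq2I$. Finally,
\[
|(T-R)(x,y,z)|\le\sqrt2\sum_j|P_{E_j}x||P_{E_j}y||P_{E_j}z|,
\]
and the last claim follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Expanding, merging and splitting}

In this subsection $\Gamma(T)\preceq I$ and $\lambda=\|T\|\ge\eta$. Fix a unit vector $\theta$ with $T(\theta,\theta,\theta)=\lambda$, unknown to the algorithm, and put $\gamma=\eta/100$. We say that a subspace $H$ is \emph{$\delta$-good} if $|P_H\theta|\ge\delta$. The bounds on dimensions and running times below hold even if $\|T\|<\eta$.

Write $T_i=T(e_i,\cdot,\cdot)$ and $A=T(\theta,\cdot,\cdot)$. Then $\sum_iT_i^2=\Gamma(T)\preceq I$ and $\|A\|_F\le1$. The first and second order conditions at the maximum say that $A\theta=\lambda\theta$ and that the eigenvalues of $A$ on $\theta^\perp$ are at most $\lambda/2$. This gap lets us recover almost all of $\theta$ from a small part of it.

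\begin{lemma}[Expanding]\label{lem:expand}
For $0<\delta<1$ there is a number $b(\delta)\ge100$, depending only on $\delta$ and $\eta$, with the following property. From a subspace $H$ one can compute a subspace $H^+$ with $\dim H^+\le b(\delta)\dim H$, such that $|\theta-P_{H^+}\theta|\le\gamma$ if $H$ is $\delta$-good. The computation is efficient when $1/\delta$ is bounded.
\end{lemma}

\begin{proof}
Put $\Psi(Q)=Q+\sum_iT_iQT_i$. For $Q\succeq0$ we have $\tr\Psi(Q)\le2\tr Q$. Since $A=\sum_i\theta_iT_i$, the Cauchy--Schwarz inequality gives $AQA\preceq\sum_iT_iQT_i$, and so $(I+A)Q(I+A)\preceq2\Psi(Q)$. Choose $k$ with $(1-\eta/4)^k\le\delta\gamma/2$. Let $H^+$ be spanned by the eigenvectors of $Q=2^k\delta^{-2}\Psi^k(P_H)$ with eigenvalue at least $\gamma^2/4$. Taking the trace gives the dimension bound with $b(\delta)=4^{k+1}(\delta\gamma)^{-2}$.

Suppose that a unit vector $x\in H$ has $\ip x\theta\ge\delta$. The matrix $(I+A)/(1+\lambda)$ fixes $\theta$, and its other eigenvalues lie in $[0,1-\eta/4]$. Hence
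\[
y=\frac{(I+A)^kx}{(1+\lambda)^k\ip x\theta}\qquad\text{satisfies}\qquad|y-\theta|\le\gamma/2 .
\]
Moreover $xx^\top\preceq P_H$ implies $yy^\top\preceq Q$, so $y$ is within $\gamma/2$ of $H^+$.
\end{proof}

We fix the following parameters, in this order:
\[
\delta_0=\frac\eta{10},\quad b_0=b(\delta_0),\quad\rho=\frac{\eta^2}{600\,b_0},\quad\delta_1=\frac{\rho\eta}6,\quad b_1=b(\delta_1),\quad r_0=\frac{128\,b_0}{\eta^2}.
\]
The next lemma shortens any list of candidates to a length that does not depend on the original length.

\begin{lemma}[Merging]\label{lem:merge}
From a list of subspaces of dimension at most $r$ one can efficiently compute a list of at most $D/\rho$ subspaces of dimension at most $b_0r$. If the first list has a $\delta_0$-good member, then the second has a $\delta_1$-good member.
\end{lemma}

\begin{proof}
Set $R=T$ once, at the start. For each $H$ on the list in turn, repeat the following until $H=0$.
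\begin{enumerate}
\item Compute $H^+$ by Lemma~\ref{lem:expand} with $\delta=\delta_0$.
\item While $H^+$ is $\rho$-dense for $R$, deflate $R$ and output the subspace $E$ used.
\item Replace $H$ by the span $H'$ of the eigenvectors of $\Gamma(R|_{H^+})$ with eigenvalue at least $\delta_0^2$.
\end{enumerate}
Since $\dim H'\le3\rho b_0\delta_0^{-2}\dim H=\frac12\dim H$, the loop ends. Lemma~\ref{lem:defl} bounds the number and the dimensions of the outputs.

Suppose that no output is $\delta_1$-good. Then $R(\theta,\theta,\theta)\ge\lambda-3\delta_1/\rho\ge\eta/2$ at all times. If $H$ is $\delta_0$-good, then in step (iii)
\[
0.45\,\eta\le\eta/2-3\sqrt2\,\gamma\le R|_{H^+}(\theta,\theta,\theta)\le\sqrt2\,|P_{H'}\theta|+\delta_0 .
\]
The last inequality comes from splitting the first argument along $H'$ and its orthogonal complement. So $H'$ is again $\delta_0$-good. A $\delta_0$-good member would therefore never become $0$, which is impossible.
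\end{proof}

\begin{lemma}[Splitting]\label{lem:split}
Let $r\ge r_0$. From a subspace $H$ of dimension at most $r$ one can efficiently sample a subspace $H'$ of dimension at most $r/(2b_0)$. If $H$ is $\delta_1$-good, then $H'$ is $\delta_0$-good with probability at least $1/g(\eta)$.
\end{lemma}

\begin{proof}
Compute $H^+$ with $\delta=\delta_1$, and put $P=P_{H^+}$ and $L=12\sqrt{b_0b_1}/\eta$. Draw a standard Gaussian vector $\zeta\in\R^D$ and form the matrix $M=T(\zeta,\cdot,\cdot)P$. Let $H'\subseteq H^+$ be spanned by the right singular vectors of $M$ with singular value at least $L\eta/2$. Return $H'$ if its dimension is at most $r/(2b_0)$, and $0$ otherwise.

Write $M=\xi AP+M'$ with $\xi=\ip\zeta\theta$. Then $M'$ is independent of $\xi$, and
\[
\E\|M'\|_F^2\le\textstyle\sum_i\|T_iP\|_F^2\le b_1r,\qquad\E|M'^\top\theta|^2\le\sum_i|T_i\theta|^2\le1 .
\]
By Markov's inequality, with probability at least $\frac12\Pr(L\le\xi\le L+1)$ we have $L\le\xi\le L+1$, $\|M'\|_F^2\le4b_1r$ and $|M'^\top\theta|\le2$. On this event $\|M\|_F^2\le8L^2+8b_1r$, so
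\[
\dim H'\le\frac{32}{\eta^2}+\frac{32\,b_1r}{L^2\eta^2}\le\frac r{2b_0}.
\]
Also $M^\top\theta=\xi\lambda P\theta+M'^\top\theta$ and $|(I-P_{H'})M^\top\theta|\le L\eta/2$. Hence $|(I-P_{H'})P\theta|\le\frac12+\frac2{L\eta}$. If $H$ is $\delta_1$-good, then $|P\theta|\ge1-\gamma$, and so $|P_{H'}\theta|\ge0.4\ge\delta_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tensor}]
We first describe a search routine. Start with the list $\{\R^D\}$ and $r=D$. While $r\ge r_0$, split each member $\lceil g(\eta)\log D\rceil$ times, merge all the results, and halve $r$. After each round the list has at most $D/\rho$ members, all of dimension at most $r$. If $\|T\|\ge\eta$, one of them is $\delta_1$-good, except with probability $D^{-2}/g(\eta)$ per round, where $g$ can be taken as large as we wish. There are at most $\log_2D$ rounds. At the end we expand every member with $\delta=\delta_1$. One of the resulting subspaces $H$ satisfies
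\[
\dim H\le b_1r_0,\qquad\|T|_H\|_F\ge T|_H(\theta,\theta,\theta)\ge\eta-3\gamma\ge\eta/2 .
\]

Now let $r_1$ be the value of $b_1r_0$ for the parameter $\eta/2$, and put $\rho'=\eta^2/(13r_1)$. Start with $R=T$ and apply the routine to $R/2$ with parameter $\eta/2$. If it finds $H$ with $\dim H\le r_1$ and $\|R|_H\|_F\ge\eta/2$, then $H$ is $\rho'$-dense. We deflate $R$ with parameter $\rho'$ and repeat. By Lemma~\ref{lem:defl} this stops after at most $D/\rho'$ deflations, and $\Gamma(R/2)\preceq I$ throughout. With high probability, $\|R\|<\eta$ at the end. Let the $v_j$ be the vectors of orthonormal bases of the subspaces used, multiplied by $\sqrt{\rho'/2}$. These subspaces have dimension at most $r_1$, so Lemma~\ref{lem:defl} gives both claims.
\end{proof}

\section{Listing the slices}\label{sec:list}

We return to the vector $X$ of Section~\ref{sec:marg}. Besides the marginal, our list keeps track of one quadratic form and one linear form. They will account for the factor $|W\theta|$ in \eqref{eq:vol} and for the point $o$.

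\begin{theorem}\label{thm:catalog}
Let $0\preceq B\preceq I$ and $|p|\le1$. One can efficiently list a bounded number of unit vectors such that, with high probability, for every unit vector $\theta$ some $\theta'$ on the list satisfies
\[
\sup|F_\theta-F_{\theta'}|\le Cs^{1/3},\qquad|\ip{B\theta}\theta-\ip{B\theta'}{\theta'}|\le Cs,\qquad|\ip p{\theta-\theta'}|\le Cs .
\]
\end{theorem}

Theorem~\ref{thm:list} follows with $s=c\eps^3$ and the directions $W\theta'$. Indeed, by the argument for \eqref{eq:esseen}, normalizing the mean and the variance changes $F_\theta$ by at most $Cs^{1/3}$. For the proof we put
\[
\Delta(x,x')=\dist(x,x')+\big||x|^2-|x'|^2\big|+|\ip{Bx}x-\ip{Bx'}{x'}|+|\ip p{x-x'}| .
\]
This function satisfies the triangle inequality, and $\Delta(x,x')\le C|x-x'|$ when $|x|,|x'|\le2$. By \eqref{eq:esseen} it suffices to achieve $\Delta(\theta,\theta')\le Cs$.

\subsection{Sparse directions}

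\begin{lemma}\label{lem:test}
One can efficiently compute vectors $v_j$ with $|v_j|\le1$ and $\sum_jv_jv_j^\top\preceq2I$, and $\delta>0$ with $1/\delta$ bounded, with the following property. If unit vectors $\theta,\theta'$ satisfy $|\ip{v_j}{\theta-\theta'}|\le\delta$ for all $j$, then $\dist(\theta,\theta')+|\ip p{\theta-\theta'}|\le Cs$.
\end{lemma}

\begin{proof}
Estimate $T_X$ within $s$ in Frobenius norm. Extend the estimate to $\R^d\oplus\R^d\oplus\R^{d^2}$, with each slot reading its own summand, and sum over the six orders of the arguments. This gives a symmetric form $T$. The matrix $\Gamma(T)$ is block diagonal, and $\Gamma(T)\preceq2(\Lambda+s)^2I$ by Lemma~\ref{lem:flat}. Apply Theorem~\ref{thm:tensor} to $T/(3\Lambda)$ with $\eta=s/\Lambda$, and project the resulting vectors onto the second summand. We obtain $N(b)\le4s|b|+g(s)\max_j|\ip{v_j}b|$ for all $b$. Add $p$ to the vectors and use Lemma~\ref{lem:compare}.
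\end{proof}

\begin{lemma}\label{lem:atoms}
One can efficiently compute a family $\mathcal A$ of vectors of norm at most $1$, called atoms, with $\sum_{u\in\mathcal A}uu^\top\preceq6I$, and bounded numbers $M,k\ge1$, with the following property. For every unit vector $\theta$ there are atoms $u_1,\dots,u_k$, possibly repeated, with $\Delta\big(\theta,\frac Mk(u_1+\dots+u_k)\big)\le Cs$.
\end{lemma}

\begin{proof}
Divide $[0,1]$ into $L=\lceil1/s\rceil$ equal intervals. Let $H_1,\dots,H_L$ be the corresponding spectral subspaces of $B$, with projections $P_l$. Put $\alpha=\delta/(3L)$, and call $H_l$ \emph{large} if $\dim H_l\ge12\alpha^{-4}$. For a random unit vector $w$ in a large $H_l$,
\[
\E\sum_j\ip{v_j}w^4\le\frac{3\sum_j|P_lv_j|^4}{(\dim H_l)^2}\le\frac6{\dim H_l}\le\frac{\alpha^4}2 .
\]
So we can find a unit vector $w_l\in H_l$ with $|\ip{v_j}{w_l}|\le\alpha$ for all $j$. The atoms in a large $H_l$ are the vectors $\pm P_lv_j$ and $\pm w_l$. The atoms in any other $H_l$ are the vectors of an orthonormal basis and their negatives. Then $\sum uu^\top\preceq6I$.

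Fix $\theta$ and write $\theta_l=P_l\theta$. If $H_l$ is not large, put $x_l=\theta_l$. Otherwise let $y$ be the point of $\alpha^{-1}\conv\{\pm P_lv_j\}$ nearest to $\theta_l$. Then $|y|\le|\theta_l|$, and the optimality condition for $y$ gives
\[
|\ip{v_j}{\theta_l-y}|\le\alpha\ip{\theta_l-y}y\le\alpha\qquad\text{for all }j.
\]
Put $x_l=y+aw_l$, with $a\in[0,2]$ chosen so that $|x_l|=|\theta_l|$.

The vector $x=\sum_lx_l$ is a unit vector with $|\ip{v_j}{\theta-x}|\le3L\alpha=\delta$. It has the same norm as $\theta$ in each $H_l$, so $\Delta(\theta,x)\le Cs$ by Lemma~\ref{lem:test}. Moreover $x\in M\conv\mathcal A$ with $M=4L\alpha^{-2}$. Draw $k=\lceil M^2/s^2\rceil$ independent random atoms with mean $x/M$. Then $\E|\frac Mk\sum u_i-x|^2\le s^2$, which finishes the proof.
\end{proof}

\subsection{Keeping boundedly many atoms}

There are about $|\mathcal A|^k$ sums of $k$ atoms, too many to try. However, each atom interacts with only a few others.

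\begin{proof}[Proof of Theorem~\ref{thm:catalog}]
Put $\xi=s/(kM^2)$ and choose a bounded $t$ with $\kappa e^{-t/\kappa}\le\xi$. For atoms $u,u'$ consider the largest of the numbers
\[
\iota_t(u,u'),\qquad\iota_t(u',u),\qquad|\ip u{u'}|,\qquad|\ip{Bu}{u'}| .
\]
Using Lemma~\ref{lem:compute}, we build a graph on $\mathcal A$ which joins distinct atoms if this number exceeds $2\xi$, and does not join them if it is below $\xi$. For fixed $u$, the squares of the four numbers sum over $u'$ to at most $12t^2+12$, because $\|J_r\|\le1$ and $\sum u'u'^\top\preceq6I$. So the graph has bounded degree.

A \emph{cluster} is a nonempty multiset of at most $k$ atoms that is connected in the graph. We attach to it the vector $y=\frac Mk\sum u$, so $|y|\le M$. Two clusters are \emph{apart} if they share no atom and no edge joins them. There are at most $g(s)|\mathcal A|$ clusters, and each fails to be apart from at most a bounded number $N_0$ of clusters.

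Let $y_1,\dots,y_m$ be pairwise apart clusters of total size at most $k$, and let $y$ be their sum. The triangle inequality gives $\iota_t(y_1+\dots+y_{j-1},y_j)\le2\xi M^2$. Applying \eqref{eq:indep} for $j=2,\dots,m$, and expanding the quadratic forms, we get
\begin{equation}\label{eq:additive}
\Big|\varphi_y-\prod_j\varphi_{y_j}\Big|\le3s\omega^2,\qquad\Big||y|^2-\sum_j|y_j|^2\Big|\le2s,\qquad\Big|\ip{By}y-\sum_j\ip{By_j}{y_j}\Big|\le2s .
\end{equation}

Next we sort the clusters into a bounded number of \emph{types}, so that clusters $y,y'$ of one type have the same size and $\Delta(y,y')\le s/k$. For this we round $|y|^2$, $\ip{By}y$, $\ip py$ and sampling estimates of $\varphi_y$ on a grid. A grid of bounded size suffices, since $\varphi_y$ is $2M$-Lipschitz and $(1+\omega^2)^{-1}$ tends to $0$. From each type we keep $kN_0+1$ clusters, or all of them if there are fewer. Our list consists of the nonzero sums of at most $k$ kept clusters, normalized to unit length. Its length is bounded.

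Given $\theta$, take the atoms from Lemma~\ref{lem:atoms} and group them into connected components. These are pairwise apart clusters $y_1,\dots,y_m$. We treat them one at a time. If $y_j$ was not kept, then its type has $kN_0+1$ kept members. One of these is apart from the other $m-1$ current clusters, and we put it in the place of $y_j$. We end with pairwise apart kept clusters of the same types. By \eqref{eq:additive}, applied to both families, their sum $y'$ satisfies $\Delta(\sum_jy_j,y')\le Cs$. Hence $\Delta(\theta,y')\le Cs$. In particular $|y'|=1+O(s)$, and $\theta'=y'/|y'|$ is as required.
\end{proof}

\begin{example}
We continue Example~\ref{ex:cube}, with $B=I$ and $p=0$. The signed coordinate vectors can play the role of the $v_j$, and atoms on different axes do not interact. Clusters on different axes have the same few types. So the list needs to involve only boundedly many of the $d$ axes.\hfill$\diamond$
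\end{example}

\section{The complexity of slicing in non-fixed dimension}

\subsection{The approximation scheme}\label{sec:approx}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $h=c\eps$ and $s=h^{13}$. The distribution functions in Theorem~\ref{thm:catalog} then differ by $O(h^2)$. For each candidate direction we estimate the distribution function within $h^2$ by sampling.

(i) Take $B=W^2/\|W\|^2$. By \eqref{eq:vol} we must maximize $\ip{B\theta}\theta^{1/2}f_\theta(t)$. The maximum is at least $c$, as a top eigenvector of $B$ shows. We return the pair $(\theta',t)$, with $\theta'$ on the list and $t\in h\mathbb Z$, that maximizes the estimate of $\ip{B\theta'}{\theta'}^{1/2}m_{\theta'}(t)$. An error $O(h^2)$ in $F_\theta$ changes $m_\theta$ by $O(h)$. By Lemma~\ref{lem:1d}, our pair loses only $O(h)$.

(ii) Put $p_0=W(o-z_0)$. We must maximize $F_\theta(\ip{p_0}\theta)$, and the maximum is at least $1/2$. If $|p_0|>1/h$, then $\theta=p_0/|p_0|$ gives $1-O(h^2)$ by Chebyshev's inequality. Otherwise take $p=hp_0$. Since $F_\theta$ is $C$-Lipschitz, the best vector on the list loses $O(h)$.

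(iii) Let $\widetilde W$ be the multiple of $W$ with smallest eigenvalue $1$. We must minimize $|\widetilde W\theta|\,f_\theta(\ip{\E X}\theta)$. By Lemma~\ref{lem:1d}, the second factor lies in $[c,C]$ and equals $(F_\theta(h)-F_\theta(-h))/2h+O(h)$. So a minimizer $\theta$ has $|\widetilde W\theta|\le C$. Let $B$ arise from $h^{12}\widetilde W^2$ by lowering all eigenvalues above $1$ to $1$. From each vector on the list, remove its component in those eigenspaces and normalize, discarding zero vectors.

The vector $\theta'$ that matches $\theta$ has $h^{-12}\ip{B\theta'}{\theta'}\le|\widetilde W\theta|^2+O(h)$. Its removed component therefore has norm $O(h^6)$. The resulting vector $\theta''$ satisfies $|\widetilde W\theta''|\le|\widetilde W\theta|+O(h)$, and $\sup|F_{\theta''}-F_\theta|=O(h^2)$ by \eqref{eq:esseen}. So the candidate with the smallest estimated value is within a factor $1+O(h)$ of the minimum.
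\end{proof}

\subsection{Hardness}\label{sec:hard}

We begin with the limit of approximation. In this subsection $n$ denotes the number of variables or vertices of the instance that we reduce from.

\begin{proof}[Proof of Theorem~\ref{thm:hard} (iv)]
Let $S\subset\R^n$ be defined by equations $x_1+x_i+x_j+x_k=0$. Deciding whether $S$ contains a vector in $\{\pm1\}^n$ is NP-hard: after fixing $x_1=1$ it is positive one-in-three satisfiability \cite{GJ}. We may assume that $n$ is large. Put $L=n^3$ and $d=nL$. Embed $\R^n$ isometrically in $\R^d$ by repeating each $x_i/\sqrt L$ on a block of $L$ coordinates. Let $\Pi$ be the orthogonal projection onto the image of $S$, and put
\[
W=\Pi+L^{-2}(I-\Pi),\qquad P=W^{-1}[-1,1]^d .
\]

Let $F(\theta)$ be the density at $0$ of $\ip X\theta$, for $X$ uniform in $[-1,1]^d$. The central slice of $P$ with normal $W\theta$ has volume $\vol(P)\,|W\theta|F(\theta)$, and no parallel slice is larger. By Busemann's theorem \cite{Bus}, $1/F$ is a norm. So $F(\theta)\le F(\bar\theta)$, where $\bar\theta$ is obtained by averaging $\theta$ over each block. Since $\Pi\theta=\Pi\bar\theta$ and $|\theta|F(\theta)\le C$,
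\begin{equation}\label{eq:avg}
|W\theta|F(\theta)\le|\Pi\bar\theta|F(\bar\theta)+CL^{-2}.
\end{equation}
For a unit vector $x\in\R^n$, identified with its image,
\begin{equation}\label{eq:edge}
F(x)=\frac1{2\pi}\int_\R\prod_i\Big(\frac{\sin(x_i\omega/\sqrt L)}{x_i\omega/\sqrt L}\Big)^L\dd\omega=\sqrt{\frac3{2\pi}}\Big(1-\frac3{20L}\sum_ix_i^4+O(L^{-2})\Big).
\end{equation}
Indeed, for $|\omega|\le\sqrt L$ the integrand equals $\exp(-\omega^2/6-\omega^4\sum x_i^4/(180L)-a)$ with $0\le a\le C\omega^6/L^2$. Elsewhere its modulus is at most $(1+\omega^2/3L)^{-L/2}$, by the bound $(\sin z/z)^2\le(1+z^2/3)^{-1}$ and concavity of the logarithm.

Suppose that $S$ contains a sign vector, and let $\theta$ give a slice within a factor $1-d^{-2}$ of the maximum. Then $\bar\theta\neq0$ by \eqref{eq:avg}; put $x=\bar\theta/|\bar\theta|$. Compare $\theta$ with the sign vector, using \eqref{eq:avg}, \eqref{eq:edge} and $\sum x_i^4=\frac1n+\sum(x_i^2-\frac1n)^2$. We obtain
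\[
(1-|\Pi x|)+\frac1L\sum_i\Big(x_i^2-\frac1n\Big)^2=O(L^{-2}).
\]
So $\sqrt n\,x$ is within $O(n^{-1/2})$ of $S$, and each of its coordinates is within $O(n^{-1/2})$ of $\pm1$. The vector of signs of $x$ satisfies every equation up to an error less than $1$, hence exactly. Testing this vector decides the instance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard} (ii)]
Computing the volume is $\#$P-hard for polytopes given by integer vertices, and for knapsack polytopes $\{x\in[0,1]^k:\ip ax\le b\}$ with positive integer data \cite{DF}. Both classes are closed under the projection $\pi$ that forgets the last coordinate. In both, the volume has a known denominator of polynomial length. It therefore suffices to compute $\vol(Q)/\vol(\pi Q)$ to any polynomial number of bits for $Q$ in these classes, and to multiply the ratios for $Q,\pi Q,\pi^2Q,\dots$.

Let $\sigma_Q(v)$ be $|v|$ times the volume of the projection of $Q$ onto $v^\perp$. By Cauchy's projection formula this is a norm, and it is at most $2^{\mathrm{poly}}|v|$. For $\eta>0$ put $P=\{(x,\eta y,\eta z):(x,y)\in Q,\ 0\le z\le1\}$, where $y,z\in\R$. For a unit vector $(u,a,a')$, the same formula gives
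\[
\eta^{-1}\sigma_P(u,a,a')=\sigma_Q(\eta u,a)+|a'|\vol Q=|a|\vol(\pi Q)+|a'|\vol Q+O(2^{\mathrm{poly}}\eta).
\]
Both volumes lie between $2^{-\mathrm{poly}}$ and $2^{\mathrm{poly}}$. At a maximizer, $(|a|,|a'|)$ is therefore within $2^{\mathrm{poly}}\sqrt\eta$ of the unit vector proportional to $(\vol\pi Q,\vol Q)$. For a small $\eta$ of polynomial length, $|a'/a|$ gives the required bits.
\end{proof}

The two remaining reductions start from vertex cover. Let $G$ be a graph with $n$ vertices, none isolated, and let $\beta$ be the size of a smallest vertex cover. Index the unit vectors of $\R^{2n}$ by pairs $(v,j)$ with $v$ a vertex and $j\in\{1,2\}$. For each vertex $v$, each edge $vv'$ and each $j$, define
\[
w_v=\big(1,\ 2e_{v,1}+2e_{v,2}-\mathbf 1\big),\qquad w_{vv',j}=-\big(1,\ 2e_{v,j}+2e_{v',j}-\mathbf 1\big).
\]
These are $N\ge2\beta+1$ distinct points of $\{\pm1\}^{2n+1}$, and $w_v+w_{v'}+w_{vv',1}+w_{vv',2}=0$ for every edge.

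\begin{lemma}\label{lem:cover}
An affine function $\ell$ with $\ell(0)\ge0$ that vanishes at none of the $N$ points is positive on at least $\beta$ of them. Some linear function, with coefficients at most $2n$ in absolute value, satisfies $|\ell|\ge1$ on all of the points and is positive on exactly $\beta$.
\end{lemma}

\begin{proof}
For each edge, $\ell$ is positive on one of the four points above. Choosing $v$ for each positive $w_v$, and an endpoint for each positive $w_{vv',j}$, gives a vertex cover. Conversely, put $a_v=2$ on a smallest cover and $a_v=-1$ elsewhere. The function $\ell(x_0,x)=\frac12\sum_{v,j}a_v(x_0+x_{v,j})$ has $\ell(w_v)=2a_v$ and $\ell(w_{vv',j})=-a_v-a_{v'}\le-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard} (iii)]
Put $d=2n+1$ and $\eta=1/(4n)$. Let $P$ be the cube $[-1,1]^d$ with the constraints $\ip wx\le d-\eta$ added for the $N$ points $w$. The removed corners are the disjoint simplices $\{w\circ(\mathbf 1-\eta z):z\in\Sigma\}$. Here $\circ$ is the coordinatewise product and $\Sigma=\{z\ge0:\sum z_i\le1\}$. For $u\ne0$,
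\[
\vol\big(P\cap\{\ip ux\ge0\}\big)=2^{d-1}-\eta^d\int_\Sigma\nu(z)\dd z,\qquad\nu(z)=\#\{w:\ip{u\circ(\mathbf 1-\eta z)}w>0\}.
\]
Outside $N$ hyperplanes, $\nu$ is locally constant, and $\nu\ge\beta$ by Lemma~\ref{lem:cover}. For the linear function of that lemma, $\nu=\beta$ on all of $\Sigma$. So for an optimal $u$ we have $\nu(z)=\beta$ at every interior point $z$ of $\Sigma$ outside these hyperplanes. Such a point is found among $dN+1$ points $(r,r^2,\dots,r^d)$ with $0<r<1/2$. This computes $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard} (i)]
Let $Q_0$ be the convex hull of the $N$ points, inside their linear span. All of them are vertices, and the origin is an interior point by the relations above. Let $Q$ be the free sum of $m$ copies of $Q_0$, with $m$ chosen below. Let $R$ be a rational centrally symmetric $2k$-gon with $k=m^2N$, and let $P$ be the free sum $Q\oplus R$. The proper faces of a free sum are the joins of proper, possibly empty, faces of the summands.

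Let $H=\{\ell=0\}$ be optimal, with $\ell$ positive somewhere on $P$. Subtracting a small positive constant from $\ell$ does not decrease the number of $i$-faces of the slice. Indeed, the $(i+1)$-faces of $P$ on which $\ell$ changes sign stay cut. Every $i$-face of $P$ inside $H$ lies in an $(i+1)$-face that is otherwise on the positive side, and these become cut and are distinct. After a change of sign and another small shift, we may assume that $\ell$ vanishes at no vertex and that $\ell(0)>0$. The $i$-faces of $P\cap H$ then correspond to the $(i+1)$-faces of $P$ with vertices of both signs.

Let $\alpha$ and $\nu$ be the fractions of positive vertices in $R$ and in $Q$. By symmetry of $R$ we have $\alpha\ge1/2$. Let $A$ count the faces of $Q$ of dimension $i$ or $i-1$, and let $A_\pm$ count those whose vertices all have the given sign. At most two edges of $R$ have both signs. So the number of $i$-faces of the slice is
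\[
2k\big(A-\alpha A_+-(1-\alpha)A_-\big)+O_i\big((mN)^{i+2}\big).
\]
Any $i+1$ vertices from different copies of $Q_0$ span an $i$-face of $Q$. The other faces counted by $A$ number $O_i(m^iN^{i+1})$. Hence the count equals
\[
2k\Big(A-\frac{(mN)^{i+1}}{(i+1)!}\big(\mu+O_i(1/m)\big)\Big),\qquad\mu=\alpha\nu^{i+1}+(1-\alpha)(1-\nu)^{i+1}.
\]

The value $\mu=(\beta/N)^{i+1}$ is attained: use the linear function of Lemma~\ref{lem:cover} on every copy and $0$ on $R$, and add a small positive constant. On the other hand, suppose that every copy has more than $\beta$ positive vertices. By convexity and $N\ge2\beta+1$,
\[
\mu\ge(2\alpha-1)\nu^{i+1}+(2-2\alpha)2^{-(i+1)}\ge\Big(\frac{\beta+1/2}N\Big)^{i+1}\ge\Big(\frac\beta N\Big)^{i+1}+(2N)^{-(i+1)}.
\]
For $m=C_iN^{i+1}$ with $C_i$ large, this contradicts optimality. By Lemma~\ref{lem:cover}, $\beta$ is therefore the least number of positive vertices in a copy of $Q_0$.
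\end{proof}

We end with three problems that our proofs leave open.

\begin{questions}
\leavevmode
\begin{enumerate}
\item Can one take $g(\eps)=2^{\mathrm{poly}(1/\eps)}$ in Theorem~\ref{thm:main}?
\item Is there a deterministic approximation scheme for explicitly given polytopes?
\item Does Theorem~\ref{thm:main} extend to sections of every fixed codimension?
\end{enumerate}
\end{questions}

\end{document}
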